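\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\KK}{\mathbf{k}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AF}{\mathbb{A}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ann}{Ann}
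\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\setlist[enumerate]{label=\textup{(\alph*)}}

\begin{document}

\title[Characterization of affine cylinders]{Characterization of affine cylinders by their automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Key words}: affine schemes, cylinders, locally nilpotent derivations, automorphism groups, ind-groups.}

\begin{abstract}
We prove that in characteristic zero every affine scheme, once multiplied by a plane, is determined by its automorphism group. If $X$ is an affine scheme, $Y$ is a connected affine scheme of finite type and $n\geq2$, then an isomorphism of abstract groups $\Aut(X\times\AF^n)\cong\Aut(Y)$ forces $Y\cong X\times\AF^n$ as schemes. Both $X$ and $Y$ may be reducible, non-normal or non-reduced, and the ground field is any field of characteristic zero. The isomorphism of schemes induces the given one on the tame subgroup, and on the whole group if the ind-group structures are respected. The statement is false for $n=1$. The proof rests on a degree bound for products of commuting automorphisms and on a criterion for a locally nilpotent derivation to have a slice.
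\end{abstract}

\maketitle

\section*{Introduction}

Whether a space can be recovered from its symmetries is an old question. For smooth manifolds the answer is always yes, by a theorem of Filipkiewicz \cite{Fil82}. For affine varieties it is usually no, since most of them have no automorphisms, and even a very large group may fail to separate them \cite{LR22}. Positive answers have been found one family at a time. Kraft \cite{Kra17} showed that $\AF^n$ is determined among connected affine varieties by its automorphism ind-group, and Cantat--Regeta--Xie \cite{CRX23} showed that the abstract group suffices over an uncountable algebraically closed field. Over such fields of characteristic zero, toric and smooth spherical varieties were treated in \cite{RvS25}. By \cite{DLR26}, a normal affine toric variety other than a torus is determined among irreducible affine varieties exactly when it has a direct factor $\AF^1$.

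D\'iaz and Samper \cite{DS26} took up the question for reducible varieties. They found non-isomorphic Stanley-Reisner varieties with the same automorphism ind-group, and proved that stabilization separates them: the ind-group $\Aut(X_\Delta\times\AF^1)$ determines $X_\Delta$ among Stanley-Reisner varieties. In all of these theorems the variety to be recognized is given by discrete data, which are read off from a torus and its root subgroups. A theorem for varieties with arbitrary moduli is known in birational geometry, where a ruled complex variety is determined by its group of birational transformations \cite{CERUvS25}. Remark~\ref{rem:comparison} compares these results with ours.

This paper shows that recognition after stabilization holds for all affine schemes. We call $X\times\AF^n$ a \emph{cylinder} over $X=\Spec R$. Its \emph{tame subgroup} is generated by $\Aut(X)$, by $\GL_n(R)$, and by the automorphisms
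$$
x_j\longmapsto x_j+f,\qquad f\in R[x_l: l\neq j].
$$
Throughout, rings are commutative $\QQ$-algebras.

\begin{maintheorem}[Theorems~\ref{thm:main} and~\ref{thm:ind}]
Let $\KK,\KK'$ be fields of characteristic zero, $X$ a nonempty affine $\KK$-scheme, $Y$ a connected affine $\KK'$-scheme of finite type, and $n\geq2$. For every isomorphism of abstract groups
$$
\theta\colon\Aut_\KK(X\times\AF^n)\longrightarrow\Aut_{\KK'}(Y)
$$
there is a unique isomorphism of schemes $X\times\AF^n\cong Y$ that induces $\theta$ on the tame subgroup.

If $\KK=\KK'$ is algebraically closed, $X$ is of finite type and $\theta$ is an isomorphism of ind-groups, then this isomorphism is defined over $\KK$ and induces $\theta$ on the whole group.
\end{maintheorem}

No symmetry is required of $X$, and nothing is assumed about the dimension or the singularities of $Y$. The abstract group therefore remembers the irreducible components of $X\times\AF^2$, the way they are glued, and the nilpotent structure. The bound $n\geq2$ is sharp: there are smooth affine curves of every genus $g\geq2$ whose products with $\AF^1$ all have the same automorphism ind-group (Proposition~\ref{prop:sharp}). One cannot recover $X$ itself, since cancellation fails for the Danielewski surfaces \cite[Chapter~10]{Fre17}. Nor can an abstract group detect a twist by an automorphism of the ground field. For connected varieties over an algebraically closed field such a twist is the only ambiguity (Corollary~\ref{cor:varieties}).

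The proof uses one countable group, the same for every $X$. Let $\Gamma_n$ be the group of automorphisms of $\QQ[x_1,\dots,x_n]$ generated by the maps $x_j\mapsto x_j+f(x_i)$ with $i\neq j$. The main step is the following criterion, in which no regularity is required of the action.

\begin{theorem*}[Theorem~\ref{thm:split}]
Let $n\geq2$ and let $Y$ be a connected affine scheme of finite type over a field of characteristic zero. Then $Y\cong X'\times\AF^n$ for some $X'$ if and only if there is a nontrivial group homomorphism $\Gamma_n\to\Aut(Y)$.
\end{theorem*}

Once both sides are known to be cylinders, the base is recovered by group theory. In the table, $Z$ is the centralizer of the group $\QQ^n$ of translations by rational vectors.

\medskip
\begin{center}
\begin{tabular}{@{}p{0.38\textwidth}p{0.56\textwidth}@{}}
\toprule
\textbf{Geometry of $X\times\AF^n$} & \textbf{The group $\Aut(X\times\AF^n)$}\\
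\midrule
The direct factor $\AF^n$ & The subgroup $\Gamma_n$ (Theorem~\ref{thm:split})\\[4pt]
The additive group $\mathcal{O}(X)^n$ & The subgroup $[\SL_n(\QQ),Z]$ (Proposition~\ref{prop:transfer})\\[4pt]
The product of $\mathcal{O}(X)$ & Conjugation by transvections (Proposition~\ref{prop:ring})\\[4pt]
Isomorphisms over $\KK$ & Isomorphisms of ind-groups (Theorem~\ref{thm:ind})\\
\bottomrule
\end{tabular}
\end{center}
\medskip

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:degrees} bounds the degree of a product of many commuting automorphisms, with an exponent that depends only on the dimension, and deduces that the generators of $\Gamma_n$ always act unipotently. Section~\ref{sec:slices} finds slices for the resulting derivations, proves the criterion above, and gives the counterexample for $n=1$. Section~\ref{sec:main} proves the Main Theorem and applies it to varieties, to Stanley-Reisner rings and to groups of polynomial automorphisms over rings.

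\section{Preliminary}\label{sec:prelim}

The proofs do not need the base to be a field. Unless stated otherwise, $\KK$ and $\KK'$ denote Noetherian $\QQ$-algebras. We identify $\Aut_\KK(\Spec A)$ with the group $\Aut_\KK(A)$ of algebra automorphisms, and compose automorphisms as maps of rings.

\subsection{Cylinders and elementary automorphisms}

Fix $n\geq2$. Let $R\neq0$ be a $\KK$-algebra, $A=R[x_1,\dots,x_n]$ and $\partial_i=\partial/\partial x_i$. For $a\in R^n$, the \emph{translation} $t_a$ is the $R$-automorphism $x\mapsto x+a$, and we write $R^n$ for the group of translations. A matrix $g\in\GL_n(R)$ acts $R$-linearly by $x\mapsto g^{-1}x$, and $\varphi\in\Aut_\KK(R)$ acts on coefficients. With these conventions
$$
g\,t_a\,g^{-1}=t_{ga},\qquad \varphi\,t_a\,\varphi^{-1}=t_{\varphi(a)}.
$$

For $i\neq j$ and $f\in\QQ[T]$, let $e_{ij}(f)$ send $x_j$ to $x_j+f(x_i)$ and fix $R$ and the other variables. These elements generate $\Gamma_n$, which is thus a subgroup of $\Aut_\KK(A)$ containing $\QQ^n$ and $\SL_n(\QQ)$. Put $\tau_j:=e_{ij}(1)$, which does not depend on $i$. Then $e_{ij}(f)$ commutes with $\tau_l$ for $l\neq i$, and
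\begin{equation}\label{eq:shift}
e_{ij}(f_1)\,e_{ij}(f_2)=e_{ij}(f_1+f_2),\qquad \tau_i\,e_{ij}(f)\,\tau_i^{-1}=e_{ij}\bigl(f(T+1)\bigr).
\end{equation}
For a positive integer $\lambda$, let $h_\lambda\in\SL_n(\QQ)$ multiply $x_i$ by $\lambda$ and $x_j$ by $\lambda^{-1}$. If $f\in\QQ\,T^m$, then
\begin{equation}\label{eq:scale}
h_\lambda\,e_{ij}(f)\,h_\lambda^{-1}=e_{ij}(f)^{\lambda^{m+1}}.
\end{equation}
Since $\Gamma_n$ is generated by divisible subgroups, \emph{it acts trivially on every finite set}.

\subsection{Derivations}

An automorphism $u$ of a ring $B$ is \emph{unipotent} if $u-\mathrm{id}$ is locally nilpotent. The series $\exp$ and $\log$ are inverse bijections between locally nilpotent derivations and unipotent automorphisms \cite[Section~2.1]{vdE00}. A \emph{slice} of a locally nilpotent derivation $\partial$ is an element $s$ with $\partial(s)=1$. The slice theorem \cite[Section~1.3]{vdE00} says that $B$ is then a polynomial ring $(\ker\partial)[s]$, and that
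\begin{equation}\label{eq:dixmier}
\pi_s(b):=\sum_{m\geq0}\frac{(-s)^m}{m!}\,\partial^m(b)
\end{equation}
is a projection of $B$ onto $\ker\partial$. These facts hold in every $\QQ$-algebra.

\begin{definition}
Let $\partial$ be a locally nilpotent derivation of a Noetherian ring $B$. A \emph{$\partial$-module} is a finitely generated $B$-module $M$ with a locally nilpotent additive map $\nabla\colon M\to M$ such that $\nabla(bv)=\partial(b)v+b\nabla(v)$ for $b\in B$ and $v\in M$.
\end{definition}

\begin{lemma}\label{lem:modules}
Let $\partial$ be a locally nilpotent derivation of a Noetherian ring $B$.
\begin{enumerate}
\item If $I$ is a $\partial$-stable ideal, the associated primes of $B/I$ are $\partial$-stable.
\item If $M,N$ are $\partial$-modules, so is $\Hom_B(M,N)$, with the operator $\phi\mapsto\nabla\phi-\phi\nabla$.
\item If $B$ is finitely generated over $\KK$ and $\partial$ is $\KK$-linear, then $\Der_\KK(B)$ is a $\partial$-module with the operator $\ad\partial=[\partial,\,\cdot\,]$, and $\exp(\ad\partial)$ is conjugation by $\exp\partial$.
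\end{enumerate}
\end{lemma}

\begin{proof}
The divisible group $\{\exp(\lambda\partial):\lambda\in\QQ\}$ permutes the finitely many associated primes, so it preserves each of them. Taking logarithms gives (a).

In (b), the $m$-th iterate of the operator sends $\phi$ to $\sum_l\binom ml\nabla^{m-l}\phi\,(-\nabla)^l$. For large $m$ this kills any given element of $M$, hence a finite set of generators. The same formula, evaluated on algebra generators, gives the local nilpotence in (c), and summing it with weights $1/m!$ gives the last assertion. Finally, evaluation on generators embeds $\Der_\KK(B)$ in a free module of finite rank.
\end{proof}

\subsection{Ind-groups}\label{subsec:ind}

Let $\KK$ be an algebraically closed field and $A$ a finitely generated $\KK$-algebra. Then $G=\Aut_\KK(A)$ is an ind-group \cite[Proposition~5.4.1]{FK18}. It is the union of the affine varieties $G_m$ formed by those $g$ for which $g$ and $g^{-1}$ send fixed generators of $A$ to polynomials of degree at most $m$ in these generators. Put $\mathfrak g:=\bigcup_mT_eG_m$. A vector of $T_eG_m$ is a $\KK[\varepsilon]$-point of $G_m$, where $\varepsilon^2=0$, and so gives an automorphism $\mathrm{id}+\varepsilon D$ of $A[\varepsilon]$. This embeds $\mathfrak g$ in $\Der_\KK(A)$, and the adjoint action becomes $\Ad(g)D=gDg^{-1}$. An automorphism $\theta$ of the ind-group $G$ has a differential $d\theta\colon\mathfrak g\to\mathfrak g$, which satisfies $d\theta\circ\Ad(g)=\Ad(\theta(g))\circ d\theta$.

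\section{Degrees of commuting automorphisms}\label{sec:degrees}

The aim of this section is Theorem~\ref{thm:unipotent}: however $\Gamma_n$ acts on a finitely generated algebra, its generators act unipotently. Until that theorem, $K$ is an algebraically closed field of characteristic zero and $S$ is a finitely generated $K$-domain of dimension $d\geq1$.

\subsection{The degree function}

We use Siu's criterion \cite[Theorem~2.2.15]{Laz04}: if $L,M$ are nef $\QQ$-divisors on a projective variety of dimension $d$ and $(M^d)>d\,(L\cdot M^{d-1})$, then $M-L$ is big. Apply it to rational multiples of $M$ and intersect with $N^{d-1}$. For nef $L,M,N$ with $(M^d)>0$ this gives
\begin{equation}\label{eq:siu}
(L\cdot N^{d-1})\ \leq\ d\,\frac{(L\cdot M^{d-1})}{(M^d)}\,(M\cdot N^{d-1}).
\end{equation}

Fix a finite-dimensional subspace $W\subseteq S$ that contains $1$ and generates $S$. For $g\in\Aut_K(S)$, the subspace $gW$ embeds $\Spec S$ in a projective space. Given finitely many $g$, choose a normal projective model of the fraction field of $S$ on which all these maps are morphisms, and let $H_g$ be the pullback of a hyperplane. Each $H_g$ is nef and $(H_g^d)\geq1$. The intersection numbers of the $H_g$ do not depend on the model. They do not change if every $g$ is replaced by $fg$, because $f$ is an automorphism of the fraction field carrying $gW$ to $fgW$.

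\begin{definition}
The \emph{degree} of $g\in\Aut_K(S)$ is $\deg g:=(H_g\cdot H_1^{d-1})$. Thus $(H_g\cdot H_f^{d-1})=\deg(f^{-1}g)$.
\end{definition}

The next lemma is standard. The deduction of (a) from Siu's criterion follows \cite{Dan20}.

\begin{lemma}\label{lem:degree}
The degree is a positive integer and has the following properties.
\begin{enumerate}
\item $\deg(fg)\leq d\,\deg f\,\deg g$.
\item The subspaces $gW$ with $\deg g\leq m$ together span a space of dimension $O(m^d)$.
\item If $W'\subseteq S$ is finite-dimensional, the degree is bounded on $\{g:gW\subseteq W'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $L=H_{fg}$, $M=H_f$ and $N=H_1$ in \eqref{eq:siu}.

Let $V$ be the normalization of the projective closure of $\Spec S$ defined by $W$, and let $H$ be the pullback of the hyperplane at infinity. Then $H$ is effective and ample, and the elements of $S$ have poles only along the components $E$ of $H$. Let $m_E(g)\geq0$ be the largest order of a pole along $E$ of an element of $gW$. The projection formula gives
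$$
\deg g=\sum_E m_E(g)\,(E\cdot H^{d-1}),
$$
where every $(E\cdot H^{d-1})$ is a positive integer. This proves (c). It also proves positivity, since $gW$ contains a nonconstant function. If $\deg g\leq m$, then $m_E(g)\leq m$ for all $E$, so $gW\subseteq H^0(V,mH)$. This proves (b).
\end{proof}

\subsection{An exchange inequality}

Lemma~\ref{lem:degree}(a) bounds the degree of a product of $m$ automorphisms by an $m$-th power. For commuting factors we lower the exponent to $d$. As in Carath\'eodory's theorem on convex hulls, the factors are removed one at a time.

\begin{lemma}\label{lem:exchange}
For any $a,a_1,\dots,a_{d+1}\in\Aut_K(S)$ there are indices $i\neq j$ such that
$$
\deg a\ \leq\ d^2\deg(a_i^{-1}a_j\,a).
$$
\end{lemma}

\begin{proof}
Put $L_i:=H_{a_ia}$, $L:=\sum_iL_i$ and $M_i:=L-L_i$. Each term in the expansion of $(L^d)$ is nonnegative and omits at least one of the $d+1$ indices. Hence $(L^d)\leq\sum_i(M_i^d)$, and we can choose $i$ with $(L^d)\leq(d+1)(M_i^d)$. On the other hand $(L^d)\geq(M_i^d)+d\,(L_i\cdot M_i^{d-1})$. Therefore $(L_i\cdot M_i^{d-1})\leq(M_i^d)$. Now \eqref{eq:siu}, applied to $L_i$, $M_i$ and $H_{a_i}$, gives
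$$
\deg a=(L_i\cdot H_{a_i}^{d-1})\leq d\,(M_i\cdot H_{a_i}^{d-1})=d\sum_{j\neq i}\deg(a_i^{-1}a_j\,a).
$$
The last sum has $d$ terms.
\end{proof}

\begin{proposition}\label{prop:product}
Let $a_1,\dots,a_m\in\Aut_K(S)$ commute, and suppose that $\deg(a_\nu^e)\leq C$ for all $\nu$ and all $1\leq e\leq2^m$. Then
$$
\deg(a_1\cdots a_m)\ \leq\ d^{\,2m+d}\,C^d.
$$
\end{proposition}

\begin{proof}
For $m\leq d$ this follows from Lemma~\ref{lem:degree}(a). For $m>d$, apply Lemma~\ref{lem:exchange} to $a=a_1\cdots a_m$ and to the first $d+1$ factors. The element $a_i^{-1}a_ja$ is a product of $m-1$ commuting factors: $a_i$ has been removed and $a_j$ has been replaced by $a_j^2$. These factors satisfy the hypothesis for $m-1$ with the same $C$, and we conclude by induction.
\end{proof}

\subsection{Unipotence}

We first treat domains. The step from slow degree growth to a linear relation among the iterates is the counting argument of Urech \cite{Ure18}.

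\begin{proposition}\label{prop:domain}
For every homomorphism $\rho\colon\Gamma_n\to\Aut_K(S)$, all the automorphisms $\rho(e_{ij}(f))$ are unipotent.
\end{proposition}

\begin{proof}
Fix $i\neq j$ and write $u_f:=\rho(e_{ij}(f))$ and $\tau:=\rho(\tau_i)$. By \eqref{eq:scale}, applied to $\tau_i=e_{ji}(1)$, there is $h$ with $h\tau h^{-1}=\tau^2$. Using binary expansions, $\tau^{\pm s}$ is a word of length $O(\log s)$ in $\tau^{\pm1}$ and $h^{\pm1}$. By Lemma~\ref{lem:degree}(a) there is therefore $c>0$ such that
\begin{equation}\label{eq:poly}
\deg(\tau^{\pm s})=O(s^c)\qquad(s\to\infty).
\end{equation}

We argue by induction on the degree $m\geq0$ of $f$, assuming that $u_p$ is unipotent whenever $\deg p<m$. A product of commuting unipotent automorphisms is unipotent, so we may take $f\in\QQ\,T^m$. Fix an integer $r>2cd^2$, a polynomial $F$ whose $r$-th derivative is $f$, and an integer $q\geq1$ with $qF\in\ZZ[T]$. Let $\Lambda$ be the group of polynomials of degree less than $m$ in $q^{-1}\ZZ[T]$. The $u_p$ with $p\in\Lambda$ form a finitely generated commutative group of unipotent automorphisms, so the subspaces $u_pW$ span a finite-dimensional space. By Lemma~\ref{lem:degree}(c), $\deg u_p$ is bounded for $p\in\Lambda$.

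Write $\Delta_sP:=P(T+s)-P(T)$. For all integers $s_1,\dots,s_r$, Taylor's formula gives
\begin{equation}\label{eq:differences}
\Delta_{s_1}\cdots\Delta_{s_r}F-s_1\cdots s_r\,f\ \in\ \Lambda.
\end{equation}
Let $N\geq2$ and $0\leq M<N^r$ be integers. The expansion of $M$ in base $N$ has $r$ terms, and each is a product of $r$ integers between $0$ and $N$. Expanding the differences in \eqref{eq:differences}, we obtain
$$
Mf=p+\sum_{\nu=1}^{r2^r}\pm F(T+s_\nu),\qquad p\in\Lambda,\quad 0\leq s_\nu\leq rN.
$$
By \eqref{eq:shift}, $u_f^M$ is the product of $u_p$ and the commuting automorphisms $a_\nu:=\tau^{s_\nu}u_F^{\pm1}\tau^{-s_\nu}$. Their number does not depend on $N$ or $M$. Since $a_\nu^e=\tau^{s_\nu}u_F^{\pm e}\tau^{-s_\nu}$, the estimate \eqref{eq:poly} gives $\deg(a_\nu^e)=O(N^{2c})$ for $e$ in any fixed finite range. Proposition~\ref{prop:product} now yields
$$
\deg(u_f^M)=O(N^{2cd}),\qquad\text{uniformly for }0\leq M<N^r.
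$$
For $w\in W$, the $N^r$ elements $u_f^M(w)$ thus lie in a space of dimension $O(N^{2cd^2})$, by Lemma~\ref{lem:degree}(b). For large $N$ they are linearly dependent, so $w$ is killed by a nonzero polynomial in $u_f$. Hence $W$ lies in a finite-dimensional $u_f$-stable subspace $W'$.

It follows that $u_f$ is locally finite on $S$, and that its eigenvalues are products of its eigenvalues on $W'$. They generate a finitely generated subgroup $\Sigma\subseteq K^*$. The eigenvalues of $u_f^e$ generate the subgroup of $e$-th powers in $\Sigma$. By \eqref{eq:scale}, $u_f$ is conjugate to its $\lambda^{m+1}$-th power for every $\lambda\geq1$, so $\Sigma$ is divisible. Hence $\Sigma$ is trivial and $u_f$ is unipotent.
\end{proof}

\begin{theorem}\label{thm:unipotent}
Let $B$ be a finitely generated $\KK$-algebra. For every homomorphism $\rho\colon\Gamma_n\to\Aut_\KK(B)$, all the automorphisms $\rho(e_{ij}(f))$ are unipotent.
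\end{theorem}

\begin{proof}
Let $u=\rho(e_{ij}(f))$, and let $I$ be maximal among the $\Gamma_n$-stable ideals on which $u-\mathrm{id}$ is locally nilpotent. Suppose that $I\neq B$, and let $\mathfrak p$ be maximal among the associated primes of $B/I$. These primes form a finite set, so $\mathfrak p$ is $\Gamma_n$-stable. The ideal $M:=\{b\in B/I:\mathfrak pb=0\}$ of $B/I$ is nonzero and $\Gamma_n$-stable. By the maximality of $\mathfrak p$, it is a torsion-free $B/\mathfrak p$-module.

We embed $M$ equivariantly in a domain. Let $L$ be the fraction field of $B/\mathfrak p$, and let $S_0$ be the subring of the polynomial ring $\operatorname{Sym}_L(M\otimes_{B/\mathfrak p}L)$ generated by $B/\mathfrak p$ and $M$. It is a finitely generated $\KK$-domain on which $\Gamma_n$ acts. Let $\KK_0$ be the image of $\KK$ in $S_0$, and let $K$ be an algebraic closure of its fraction field. The finitely generated $K$-algebra $S_0\otimes_{\KK_0}K$ is nonzero and flat over $S_0$. Any minimal prime of it is $\Gamma_n$-stable, and contracts to zero in $S_0$ by flatness. The quotient $S$ by such a prime is a $K$-domain with an action of $\Gamma_n$, and it contains $M$ equivariantly.

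By Proposition~\ref{prop:domain}, or trivially if $S=K$, the map $u-\mathrm{id}$ is locally nilpotent on $M$. It is then locally nilpotent on the preimage of $M$ in $B$, which contradicts the choice of $I$.
\end{proof}

\section{Slices and the automorphism group}\label{sec:slices}

By Theorem~\ref{thm:unipotent}, an abstract action of $\Gamma_n$ provides locally nilpotent derivations. We show that those attached to the translations have slices, as a consequence of the surjectivity of differentiation on $\QQ[T]$. We then record two computations in the automorphism group of a cylinder.

\subsection{From derivations to slices}

\begin{proposition}\label{prop:slice}
Let $\partial$ be a locally nilpotent derivation of a Noetherian ring $B$. Let $M$ be a $\partial$-module that is generated over $B$ by an additive subgroup $E$ with $\nabla E=E$.
\begin{enumerate}
\item If $\Supp M=\Spec B$, then $\partial$ has a slice.
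\item In general, no prime in $\Supp M$ contains $\partial(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first note that $\nabla M=M$. Given $b\in B$ and $v\in E$, write $v=\nabla v'$ with $v'\in E$. Then $bv=\nabla(bv')-\partial(b)v'$. Induction on the least $m$ with $\partial^m(b)=0$ shows that $bv\in\nabla M$.

(a) Let $I$ be maximal among the ideals with $\partial I=I$; the zero ideal is one of them. Suppose that $I\neq B$, and let $\mathfrak p$ be maximal among the associated primes of $B/I$. By Lemma~\ref{lem:modules}(a), $\mathfrak p$ is $\partial$-stable, and hence so is its annihilator in $B/I$. By local nilpotence, this annihilator contains an element $z\neq0$ with $\partial z=0$. The maximality of $\mathfrak p$ gives $\Ann z=\mathfrak p$. Multiplication by $z$ is thus an injection $B/\mathfrak p\to B/I$ that commutes with $\partial$.

Since $\mathfrak p\in\Supp M$, there is a nonzero $B$-linear map from $M$ to the fraction field of $B/\mathfrak p$. Clearing denominators gives $\Hom_B(M,B/\mathfrak p)\neq0$. By Lemma~\ref{lem:modules}(b), this module contains an element $\phi\neq0$ with $\partial\phi=\phi\nabla$. Then $J:=z\,\phi(M)$ is a nonzero ideal of $B/I$, and $\partial J=z\,\phi(\nabla M)=J$. Its preimage $I'$ in $B$ satisfies $\partial I'+I=I'$ and $I=\partial I\subseteq\partial I'$. So $\partial I'=I'$, which contradicts the choice of $I$. Therefore $\partial B=B$, and $\partial$ has a slice.

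(b) The Leibniz rule shows that $\Ann M$ is $\partial$-stable. Applying (a) to $B/\Ann M$ gives $s\in B$ with $\partial(s)\equiv1$ modulo $\Ann M$.
\end{proof}

\begin{theorem}\label{thm:split}
Let $n\geq2$, let $B$ be a finitely generated $\KK$-algebra, and let $\rho\colon\Gamma_n\to\Aut_\KK(B)$ be a homomorphism. There is a $\Gamma_n$-stable decomposition $B=B_1\times B_0$ such that:
\begin{enumerate}
\item $\Gamma_n$ acts trivially on $B_0$;
\item $B_1=R'[\xi_1,\dots,\xi_n]$ is a polynomial ring over a $\KK$-subalgebra $R'$, and $\rho(t_a)$ acts on it as the translation $\xi\mapsto\xi+a$ for every $a\in\QQ^n$.
\end{enumerate}
In particular, a connected affine $\KK$-scheme of finite type has the form $X'\times\AF^n$ if and only if $\Gamma_n$ acts nontrivially on it by $\KK$-automorphisms.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:unipotent} we can define locally nilpotent derivations
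$$
D_{ij}(f):=\log\rho(e_{ij}(f)),\qquad \delta_j:=\log\rho(\tau_j)=D_{ij}(1).
$$
The map $D_{ij}\colon\QQ[T]\to\Der_\KK(B)$ is additive, hence $\QQ$-linear. By \eqref{eq:shift}, it intertwines the shift $f\mapsto f(T+1)$ with conjugation by $\exp\delta_i$, and its image is centralized by $\exp\delta_l$ for $l\neq i$. The logarithm of the shift is $d/dT$, so Lemma~\ref{lem:modules}(c) gives
\begin{equation}\label{eq:brackets}
[\delta_i,D_{ij}(f)]=D_{ij}(f'),\qquad [\delta_l,D_{ij}(f)]=0\quad(l\neq i).
\end{equation}
In particular the $\delta_i$ commute.

We first find the decomposition. Let $M_{ij}\subseteq\Der_\KK(B)$ be the $B$-module generated by $D_{ij}(\QQ[T])$. By \eqref{eq:brackets}, it is a $\delta_i$-module that satisfies the hypothesis of Proposition~\ref{prop:slice}. Let $U_i$ be the open set of primes that do not contain $\delta_i(B)$. Part (b) of that proposition gives the middle inclusion in
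$$
\Supp(B\delta_j)\ \subseteq\ \Supp M_{ij}\ \subseteq\ U_i\ \subseteq\ \Supp(B\delta_i),
$$
and the other two follow from the definitions. These inclusions hold for every ordered pair $i\neq j$, so all the sets involved are equal to a single open and closed subset $\Spec B_1$. Write $B=B_1\times B_0$. Derivations kill idempotents, so $\Gamma_n$ preserves both factors. All the $D_{ij}(f)$ vanish on $B_0$, which gives (a). From now on we assume $B=B_1$, so that $\Supp M_{ij}=\Spec B$.

We construct, by induction on $i$, elements $\xi_1,\dots,\xi_i$ such that $(\delta_l\xi_m)_{l,m\leq i}$ is the identity matrix. Suppose that $\xi_1,\dots,\xi_{i-1}$ have been found. Repeated use of the slice theorem gives
$$
B=C[\xi_1,\dots,\xi_{i-1}],\qquad C:=\bigcap_{l<i}\ker\delta_l .
$$
The algebra $C$ is $\delta_i$-stable, and it is finitely generated because it is also a quotient of $B$. Choose $j\neq i$ and let $N\subseteq\Der_\KK(B)$ be the $C$-module generated by $D_{ij}(\QQ[T])$. By \eqref{eq:brackets}, the elements of $N$ commute with $\delta_1,\dots,\delta_{i-1}$, so they send $C$ and $\xi_1,\dots,\xi_{i-1}$ into $C$. Evaluation on generators therefore embeds $N$ in a free $C$-module of finite rank, and $N$ is finitely generated. An element of $C$ that annihilates $N$ also annihilates $M_{ij}$, so it is nilpotent. Hence $\Supp N=\Spec C$.

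Proposition~\ref{prop:slice}(a), applied to $C$, $\delta_i|_C$ and $(N,\ad\delta_i)$, gives $\xi_i\in C$ with $\delta_i\xi_i=1$. The projection $\pi_{\xi_i}\colon B\to\ker\delta_i$ of \eqref{eq:dixmier} commutes with $\delta_l$ for $l<i$. Replacing $\xi_m$ by $\pi_{\xi_i}(\xi_m)$ for $m<i$ completes the induction.

For $i=n$ we obtain $B=R'[\xi_1,\dots,\xi_n]$ with $R'=\bigcap_l\ker\delta_l$ and $\delta_l=\partial/\partial\xi_l$. Since $\rho(t_a)=\exp(\sum_la_l\delta_l)$, this proves (b). The last assertion follows, because $\Gamma_n$ acts faithfully on every nonempty cylinder $X'\times\AF^n$.
\end{proof}

\begin{example}
The theorem puts only the translations in standard form. Let $\Gamma_n$ act diagonally on $\AF^n\times\AF^n$, with coordinates $x,y$. One can take $\xi=(x+y)/2$ and $R'=\KK[x_1-y_1,\dots,x_n-y_n]$, and $R'$ is not stable under $e_{12}(T^2)$. Such actions are excluded in Section~\ref{sec:main} because $\theta$ is surjective.
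\end{example}

\subsection{The automorphism group of a cylinder}

\begin{lemma}\label{lem:centralizer}
Let $A=R[x_1,\dots,x_n]$ and let $B_0$ be a $\KK$-algebra, possibly zero, on which the translations act trivially.
\begin{enumerate}
\item The centralizer of $\QQ^n$ in $\Aut_\KK(A\times B_0)$ is $R^n\rtimes\bigl(\Aut_\KK(R)\times\Aut_\KK(B_0)\bigr)$.
\item A ring automorphism of $A$ that commutes with all of $R^n$ belongs to $R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
An automorphism $g$ that commutes with $\QQ^n$ commutes with the $\partial_i=\log\tau_i$. It preserves the image $A\times0$ of $\partial_1$ and its annihilator $0\times B_0$. It also preserves the common kernel $R$ of the $\partial_i$ in $A$. Finally, $g(x_i)-x_i$ is killed by every $\partial_l$, so it lies in $R$. This proves (a). Part (b) follows from (a) with $\KK=\QQ$ and the formula $\varphi t_a\varphi^{-1}=t_{\varphi(a)}$.
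\end{proof}

With a single variable there are no transvections, and the group may retain only the vector space underlying $R$.

\begin{proposition}\label{prop:sharp}
Let $\KK$ be an algebraically closed field. There are smooth affine curves $X_g$, $g\geq2$, such that the surfaces $X_g\times\AF^1$ are pairwise non-isomorphic as schemes and have isomorphic automorphism ind-groups. Hence the Main Theorem fails for $n=1$.
\end{proposition}

\begin{proof}
A smooth projective curve of genus $g\geq2$ has a finite automorphism group, so it has a point with trivial stabilizer. Let $X_g$ be the complement of such a point. Then $\Aut_\KK(X_g)$ is trivial and $\mathcal O(X_g)^*=\KK^*$.

Every morphism from $\AF^1$ to a curve of positive genus is constant. So an isomorphism between products of such curves with $\AF^1$ induces an isomorphism of the curves. An isomorphism of schemes between two of our surfaces preserves units, so it is defined over $\KK$ up to a field automorphism, and it therefore preserves the genus. It also follows that $\Aut_\KK(X_g\times\AF^1)$ consists of the maps $x\mapsto\lambda x+f$ with $\lambda\in\KK^*$ and $f\in\mathcal O(X_g)$. The vector spaces $\mathcal O(X_g)$ all have countably infinite dimension, and any linear isomorphism between two of them induces an isomorphism of the ind-groups $\mathcal O(X_g)\rtimes\KK^*$.
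\end{proof}

\section{The characterization theorem}\label{sec:main}

In this section $n\geq2$, $R$ is any nonzero $\KK$-algebra, $A=R[x_1,\dots,x_n]$, and $B$ is a finitely generated $\KK'$-algebra. We fix an isomorphism of abstract groups
$$
\theta\colon\Aut_\KK(A)\longrightarrow\Aut_{\KK'}(B).
$$
Theorem~\ref{thm:split}, applied to $\theta|_{\Gamma_n}$, gives $B=B_1\times B_0$ with $B_1=R'[\xi_1,\dots,\xi_n]$. Here $R'\neq0$ because $\theta$ is injective. We write $t'_a$ for the translations of $B_1$ and $\partial'_i$ for $\partial/\partial\xi_i$, so that $\theta(t_a)=t'_a$ for $a\in\QQ^n$. We show that $\theta$ matches the full translation groups, and then that the resulting bijection $R\to R'$ is multiplicative.

\begin{proposition}\label{prop:transfer}
With this notation:
\begin{enumerate}
\item there is an additive bijection $\alpha\colon R\to R'$ with $\alpha(1)=1$ such that $\theta(t_a)=t'_{\alpha(a)}$ for all $a\in R^n$, where $\alpha$ is applied to each coordinate;
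\item $\Aut_{\KK'}(B_0)$ is trivial, and $\Aut_{\KK'}(B)=\Aut_{\KK'}(B_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $Z$ and $Z'=\theta(Z)$ be the centralizers of $\QQ^n$ in the two groups. By Lemma~\ref{lem:centralizer},
$$
Z=R^n\rtimes\Aut_\KK(R),\qquad Z'=R'^{\,n}\rtimes Q,\qquad Q:=\Aut_{\KK'}(R')\times\Aut_{\KK'}(B_0).
$$
For $g\in\SL_n(\QQ)$, let $g'$ be the automorphism of $B$ given by the same matrix acting on $\xi$, with $R'$ and $B_0$ fixed. Both $\theta(g)$ and $g'$ act on $\QQ^n$ by $g$, so $\theta(g)\in Z'g'$. Thus $\theta$ maps $Z\rtimes\SL_n(\QQ)$ into $R'^{\,n}\rtimes(Q\times\SL_n(\QQ))$. Composing with the projection to $Q$ gives a homomorphism $p\colon Z\rtimes\SL_n(\QQ)\to Q$ with $p(Z)=Q$.

We claim that $p$ is trivial on $\SL_n(\QQ)$. Given $g_1,g_2\in\SL_n(\QQ)$, choose $z\in Z$ with $p(z)=p(g_2)$. Since $\SL_n(\QQ)$ commutes with $\Aut_\KK(R)$, we have $[g_1,z]\in R^n$. Hence $p([g_1,g_2])=p([g_1,z])$ lies in the commutative group $p(R^n)$. The group $\SL_n(\QQ)$ is perfect, so its image under $p$ is both commutative and perfect. This proves the claim, which says that $\theta(g)\in R'^{\,n}g'$.

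The vectors $ga-a$, with $g\in\SL_n(\QQ)$ and $a\in R^n$, generate $R^n$, and likewise for $R'$. Consequently
$$
[\SL_n(\QQ),Z]=R^n,\qquad [\theta(\SL_n(\QQ)),Z']=R'^{\,n},
$$
and $\theta$ restricts to an $\SL_n(\QQ)$-equivariant isomorphism $R^n\to R'^{\,n}$. As $\SL_n(\QQ)$ spans the algebra of rational $n\times n$ matrices, this isomorphism commutes with the matrix units. It is therefore given by one additive bijection $\alpha$ in all coordinates. It is the identity on $\QQ^n$, so $\alpha(1)=1$.

(b) By Lemma~\ref{lem:centralizer}(b), $R^n$ is its own centralizer, and hence so is $\theta(R^n)=R'^{\,n}$. The group $\Aut_{\KK'}(B_0)$ centralizes $R'^{\,n}$ and meets it trivially, so it is trivial. Thus no connected component of $\Spec B_0$ has a nontrivial automorphism, whereas every connected component of $\Spec B_1$ has translations. It follows that every automorphism of $B$ preserves both factors.
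\end{proof}

From now on we regard $\theta$ as an isomorphism onto $\Aut_{\KK'}(B_1)$.

\begin{proposition}\label{prop:ring}
The map $\alpha\colon R\to R'$ is an isomorphism of rings.
\end{proposition}

\begin{proof}
Fix $r\in R$. Let $e\in\GL_n(R)$ be the transvection that adds $r$ times the second coordinate of a vector to the first, and put $g:=\theta(e)$. Apply $\theta$ to the relations $et_ae^{-1}=t_{ea}$ and take logarithms. For all $b\in R$ we obtain
$$
g\,\bigl(\alpha(b)\partial_1'\bigr)\,g^{-1}=\alpha(b)\partial_1',\qquad
g\,\bigl(\alpha(b)\partial_2'\bigr)\,g^{-1}=\alpha(b)\partial_2'+\alpha(rb)\partial_1'.
$$
For any derivation $D$ and any $c\in B_1$ one has $g(cD)g^{-1}=g(c)\,gDg^{-1}$. The first relation, together with its case $b=1$, therefore shows that $g$ fixes $R'$ pointwise. By the case $b=1$ of the second relation, the left side of that relation is then $\alpha(b)\bigl(\partial_2'+\alpha(r)\partial_1'\bigr)$. Evaluating at $\xi_1$ gives $\alpha(rb)=\alpha(r)\alpha(b)$.
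\end{proof}

\begin{theorem}\label{thm:main}
Let $n\geq2$, let $R\neq0$ be a $\KK$-algebra, $A=R[x_1,\dots,x_n]$, and let $B$ be a finitely generated $\KK'$-algebra. Let $\theta\colon\Aut_\KK(A)\to\Aut_{\KK'}(B)$ be an isomorphism of groups. Then $B=B_1\times B_0$, where $\Aut_{\KK'}(B_0)$ is trivial and $\Aut_{\KK'}(B)=\Aut_{\KK'}(B_1)$, and there is a unique isomorphism of rings $\Phi\colon A\to B_1$ such that
$$
\theta(g)=\Phi\,g\,\Phi^{-1}\qquad\text{for every tame }g.
$$
If $\Spec B$ is connected, then $B=B_1\cong A$.
\end{theorem}

\begin{proof}
The decomposition is the one of Proposition~\ref{prop:transfer}. Let $\sigma$ and $\sigma'$ be the involutions $x\mapsto-x$ and $\xi\mapsto-\xi$. Both $\theta(\sigma)$ and $\sigma'$ invert every translation, so $\theta(\sigma)=t'_c\,\sigma'$ for some $c\in R'^{\,n}$, by Lemma~\ref{lem:centralizer}(b). Replace $\xi$ by $\xi+c/2$. This does not change the translations, and it gives $\theta(\sigma)=\sigma'$. Define $\Phi$ by $\Phi|_R=\alpha$ and $\Phi(x_i)=\xi_i$. By Proposition~\ref{prop:ring}, it is an isomorphism of rings.

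Put $\psi(g):=\Phi^{-1}\theta(g)\Phi$. This is a homomorphism from $\Aut_\KK(A)$ to the group of ring automorphisms of $A$. The subgroup $P:=\{g:\psi(g)=g\}$ contains $R^n$ and $\sigma$. If $gR^ng^{-1}\subseteq P$, then $g^{-1}\psi(g)$ commutes with $R^n$. By Lemma~\ref{lem:centralizer}(b),
\begin{equation}\label{eq:defect}
gR^ng^{-1}\subseteq P\quad\Longrightarrow\quad\psi(g)=g\,t_c\ \text{ for some }c\in R^n.
\end{equation}
This applies to every $g$ in $\GL_n(R)$ or in $\Aut_\KK(R)$. Such a $g$ commutes with $\sigma$, hence so do $\psi(g)$ and $t_c$. Thus $c=0$ and $g\in P$.

It remains to treat $g=\exp(f\partial_j)$ with $f\in R[x_l:l\neq j]$. We use induction on the degree $m$ of $f$, and may assume that $f$ is homogeneous and $m\geq1$. For a translation $t$, the polynomial $f-t(f)$ has degree less than $m$, so
$$
gtg^{-1}=\exp\bigl((f-t(f))\partial_j\bigr)\,t\ \in\ P .
$$
By \eqref{eq:defect}, $\psi(g)=gt_c$. The homothety $h\colon x\mapsto2x$ lies in $P$, and satisfies $ht_ch^{-1}=t_{c/2}$ and $hgh^{-1}=g^N$ with $N=2^{m-1}$. Applying $\psi$ to the last relation gives
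$$
g^N\,t_{c/2}=(g\,t_c)^N .
$$
Evaluating at $x_l$ with $l\neq j$ gives $c_l/2=Nc_l$, so $c_l=0$. Then $t_c$ commutes with $g$, and the same relation gives $c_j/2=Nc_j$. Hence $c=0$, and $P$ contains the tame subgroup.

Two isomorphisms $\Phi$ with the stated property differ by a ring automorphism of $A$ that commutes with $R^n$ and with $\sigma$. By Lemma~\ref{lem:centralizer}(b), this automorphism is the identity.
\end{proof}

The theorem makes no claim about $\theta$ outside the tame subgroup, nor that $\Phi$ carries $\KK$ to $\KK'$. For isomorphisms of ind-groups both points can be settled.

\begin{theorem}\label{thm:ind}
In Theorem~\ref{thm:main}, suppose that $\KK=\KK'$ is an algebraically closed field, $R$ is finitely generated, $\Spec B$ is connected, and $\theta$ is an isomorphism of ind-groups. Then $\Phi$ is $\KK$-linear and $\theta(g)=\Phi g\Phi^{-1}$ for every $g\in\Aut_\KK(A)$.
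\end{theorem}

\begin{proof}
For $\lambda\in\KK$ we have $\alpha(\lambda)=\theta(t_{(\lambda,0,\dots,0)})(\xi_1)-\xi_1$. So $\alpha|_\KK$ is a polynomial map from $\KK$ to a finite-dimensional subspace of $B$. It is the identity on $\QQ$, hence on $\KK$. Thus $\Phi$ is $\KK$-linear. Identifying $B$ with $A$ through $\Phi$, we may assume that $\theta$ is an automorphism of the ind-group $\Aut_\KK(A)$ fixing every tame element.

Let $\mathfrak g\subseteq\Der_\KK(A)$ be as in Section~\ref{subsec:ind}, and put $\eta:=d\theta-\mathrm{id}$. Then $\eta$ commutes with $\Ad(g)$ for every tame $g$. Grade $A$ by the degree in $x$. The homothety $h\colon x\mapsto2x$ acts by $2^m$ on derivations of degree $m$. Hence $\mathfrak g=\bigoplus_{m\geq-1}\mathfrak g_m$ is graded and $\eta$ preserves degrees. The derivations of degree $-1$ are the $\sum_ia_i\partial_i$ with $a\in R^n$. They are tangent to the curves $\lambda\mapsto t_{\lambda a}$, so they lie in $\mathfrak g$ and $\eta$ kills them.

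Let $D\in\mathfrak g_m$ with $m\geq0$, and suppose that $\eta$ vanishes in degrees less than $m$. For every translation $t$, the derivation $\Ad(t)D-D$ has components only in those degrees. Hence $\eta(D)$ is fixed by all translations, and so commutes with every $r\partial_i$, $r\in R$. This means that $\eta(D)$ kills $R$ and sends each $x_i$ into $R$, so $\eta(D)\in\mathfrak g_{-1}\cap\mathfrak g_m=0$. By induction, $d\theta=\mathrm{id}$.

For any $g$ it follows that $g^{-1}\theta(g)$ acts trivially on $\mathfrak g$. It commutes with $\mathfrak g_{-1}$, so it is a translation by Lemma~\ref{lem:centralizer}(b). It also commutes with $\sum_ix_i\partial_i\in\mathfrak g$, so it is the identity.
\end{proof}

\begin{remark}[Relation to earlier characterizations]\label{rem:comparison}
When $X$ is a point, $Y$ is reduced and $\KK=\KK'$ is uncountable and algebraically closed, the conclusion $Y\cong\AF^n$ is due to \cite[Theorem~A]{CRX23}. That theorem also covers $n=1$ and positive characteristic, which ours does not. For automorphisms of $\Aut(\AF^n_{\mathbb C})$, the statement on the tame subgroup is due to D\'eserti \cite{Des06} for $n=2$ and to Kraft--Stampfli \cite{KS13} in general. The statement on ind-groups for $\AF^n$ is in \cite{Kra17,KYE18}.

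The use of translation groups and their centralizers goes back to these papers. It also appears in the birational theorem of \cite{CERUvS25}, where one factor $\AF^1$ is enough. That theorem concerns irreducible varieties and recovers the function field, so it does not see singularities or gluing. In \cite{CRX23,RvS25,CERUvS25}, unipotent elements are found by using the uncountability of the field. Here that role is played by Proposition~\ref{prop:product}.
\end{remark}

For reduced schemes the ground field is determined by the coordinate ring, and Theorem~\ref{thm:main} becomes an equivalence. For a field automorphism $\gamma$ of $\KK$, let $X^\gamma$ be the base change of $X$ along $\gamma$.

\begin{corollary}\label{cor:varieties}
Let $\KK$ be a field and $n\geq2$. Let $X$ and $Y$ be connected affine $\KK$-schemes of finite type, each with a $\KK$-point, and assume that $X$ is reduced. Then $\Aut_\KK(X\times\AF^n)\cong\Aut_\KK(Y)$ as abstract groups if and only if $Y\cong X^\gamma\times\AF^n$ over $\KK$ for some field automorphism $\gamma$.
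\end{corollary}

\begin{proof}
Base change along $\gamma$ induces an isomorphism of automorphism groups, which gives one direction. For the other, Theorem~\ref{thm:main} gives an isomorphism of coordinate rings, and in particular $Y$ is reduced. We must see that this isomorphism maps $\KK$ onto $\KK$. It is enough to show that $\KK$ contains every subfield of $\mathcal O(V)$ whenever $V$ is reduced, connected, of finite type and has a $\KK$-point $v$.

Let $f\notin\QQ$ belong to such a subfield. Then $f-m$ is a unit for every $m\in\ZZ$. The image of $f\colon V\to\AF^1$ is constructible and misses infinitely many points, so it is a finite set of closed points. By connectedness it is the single point $f(v)$. As $V$ is reduced, $f=f(v)\in\KK$.
\end{proof}

In the setting of \cite{DS26}, a second stabilization removes both the ind-group structure and the restriction to Stanley-Reisner varieties.

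\begin{corollary}\label{cor:sr}
Let $\KK$ be an algebraically closed field and let $X_\Delta$ be the Stanley-Reisner variety of a finite simplicial complex $\Delta$. If $Y$ is a connected affine $\KK$-scheme of finite type and $\Aut_\KK(Y)\cong\Aut_\KK(X_\Delta\times\AF^2)$ as abstract groups, then $Y\cong X_\Delta\times\AF^2$ over $\KK$. If moreover $Y=X_{\Delta'}\times\AF^2$, then $\Delta\cong\Delta'$.
\end{corollary}

\begin{proof}
The variety $X_\Delta$ is reduced, connected and defined over $\QQ$, so Corollary~\ref{cor:varieties} applies and $X_\Delta^\gamma\cong X_\Delta$. For the last assertion, $X_\Delta\times\AF^1$ is the Stanley-Reisner variety of the cone over $\Delta$. We can therefore apply twice the cancellation statement \cite[Corollary~4.11]{DS26}, which rests on \cite{BG96}: if $X_\Delta\times\AF^1\cong X_{\Delta'}\times\AF^1$, then $\Delta\cong\Delta'$.
\end{proof}

Finally, if one keeps only the automorphisms over the base, the base itself is recovered.

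\begin{corollary}\label{cor:rings}
Let $R$ and $S$ be nonzero Noetherian $\QQ$-algebras and let $m,n\geq2$. The groups $\Aut_R(R[x_1,\dots,x_n])$ and $\Aut_S(S[y_1,\dots,y_m])$ are isomorphic if and only if $m=n$ and $R\cong S$.
\end{corollary}

\begin{proof}
Suppose that the groups are isomorphic and, by symmetry, that $n\geq m$. Apply Propositions~\ref{prop:transfer} and~\ref{prop:ring} with $\KK=R$, $\KK'=S$ and $B=S[y_1,\dots,y_m]$. Every connected component of $\Spec B$ has nontrivial automorphisms, so $B_0=0$. Thus $B=R'[\xi_1,\dots,\xi_n]$ with $S\subseteq R'\cong R$.

The module $\Der_S(B)$ is free of rank $m$, and $D\mapsto(D\xi_i)_i$ maps it onto $B^n$. Hence $m=n$ and this map is bijective, so the $\partial/\partial\xi_i$ generate $\Der_S(B)$. The derivations $\partial/\partial y_j$ therefore kill $R'$, which gives $R'=S$. The converse is clear.
\end{proof}

\end{document}
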